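\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\vep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Rc}{\check R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\slth}{\widehat{\mathfrak{sl}}_2}
\newcommand{\ev}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf Vertex Operators of $U_q(\slth)$ and\\[2mm]
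the Massive Continuum Limit of the XXZ Chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Treating the type I vertex operators of $U_q(\slth)$ as unitary operators, we construct the continuum limit of the antiferromagnetic XXZ chain as $q\to-1$ at fixed mass. We prove that all space-time correlation functions of the spin current converge. The limit is a Wightman quantum field theory with a mass gap and a non-zero truncated four-point function. Its two-point function has the short-distance normalization of the level-one current algebra, approached more slowly than any power. This is the limit that has long been expected to give the $SU(2)$-invariant Thirring model, an asymptotically free theory with a dynamically generated mass.
\end{abstract}

\section{The Vertex Operators}

Vertex operators, defined as intertwiners for $U_q(\slth)$ \cite{DFJMN,JM} and for the elliptic quantum group $U_{q,p}(\slth)$ \cite{Konno}, serve to solve off-critical lattice models and to reach the massive field theories behind them. We carry out the passage to a field theory for $U_q(\slth)$ at level one. The result is Theorem \ref{main}. This section collects the algebraic facts from \cite{JM} and puts them in Hilbert space form.

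\subsection{Type I Vertex Operators}

Let $q=-e^{-\vep}$ with $0<\vep\le1$, and set
\[
L=\frac{\pi^2}{\vep},\qquad a=4e^{-L/2},\qquad
\gamma=\frac{\vep}{\pi\sinh\vep},\qquad
s(u)=\frac{\sin(\vep u/\pi)}{\sinh\vep}.
\]
The number $a$ will be the lattice spacing. Positive constants $C$ do not depend on $\vep$, and $o(1)$ refers to $\vep\to0$.

The sum of the two level-one modules is realized as
\[
V(\Lambda_0)\oplus V(\Lambda_1)=\C[a_{-1},a_{-2},\dots]\otimes\bigoplus_{n\in\Z}\C e^{n\al_1/2}.
\]
Let $N$ be the degree in the oscillators, and define
\begin{equation}\label{D}
\phi=\frac{h_1}{2}-\frac14,\qquad D=\frac{\vep}{\pi}\Bigl(2\phi^2-\frac18+2N\Bigr).
\end{equation}
Thus $\pi D/\vep$ is the principal degree.

We use the Hermitian form for which the highest weight vectors have norm one, $t_i^\dagger=t_i$ and $f_i^\dagger=qt_i^{-1}e_i$. It is positive definite. Indeed, up to a positive factor on each weight space, its Gram matrix in the global crystal basis tends to the identity as $q\to0$ \cite{Kas}, and it is non-degenerate for real $0<|q|<1$. Let $\cH=\cH_0\oplus\cH_1$ be the completion. Vectors of the uncompleted module are called finite.

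The type I vertex operators are the intertwiners $V(\Lambda_i)\to V(\Lambda_{1-i})\otimes V_\zeta$, where $V_\zeta$ is the two-dimensional evaluation module in the principal gradation. We put $\zeta=e^{-i\vep u/\pi}$. We write $\Phi_\pm(u)$ for the components in the normalization of \cite{JM}, multiplied by $\bigl((q^2;q^4)_\infty/(q^4;q^4)_\infty\bigr)^{1/2}$.

\begin{prop}\label{VO}
\begin{enumerate}
\item[(1)] $\Phi_\al(u)=e^{-iuD}\Phi_\al(0)e^{iuD}$ and $[\phi,\Phi_\al(u)]=-\frac{\al}{2}\Phi_\al(u)$.
\item[(2)] $\Phi_\al(u)^\dagger=\Phi_{-\al}(\bar u+i\pi)$.
\item[(3)] For real $u$, we have $\sum_\al\Phi_\al(u)^\dagger\Phi_\al(u)=1$ and $\Phi_\al(u)\Phi_\beta(u)^\dagger=\delta_{\al\beta}$.
\item[(4)] For real $u,v$, we have
$\Phi_\beta(v)\Phi_\al(u)=\sum\Rc(u-v)_{\al\beta,\al'\beta'}\Phi_{\beta'}(u)\Phi_{\al'}(v)$.
Here $\Rc(u)\Rc(-u)=1$, and up to a scalar of modulus one
\[
\Rc(u)=\begin{pmatrix}1&&&\\&c&b&\\&b&c&\\&&&1\end{pmatrix},\qquad
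c=\frac{\sinh\vep}{\sinh(\vep+i\vep u/\pi)},\qquad b=-is(u)\,c .
\]
\item[(5)] For a finite vector $w$, the function $\Phi_\al(u)w$ is holomorphic with values in $\cH$ for $\im u<3\pi/2$.
\item[(6)] The vector $|\Lambda_0\rangle$ is cyclic for the Fourier modes of $\Phi_\pm$.
\end{enumerate}
\end{prop}

\begin{proof}
Statements (1) and (4) are in \cite[Chapter 6 and Appendix A]{JM}. So is (3), with $\Phi_{-\al}(u+i\pi)$ in place of $\Phi_\al(u)^\dagger$. The operators $\Phi_{-\al}(u+i\pi)$ are the components of the intertwiner in the opposite direction, which is unique up to a scalar. The operation $\dagger$ commutes with the coproduct of \cite{JM}, and $V_\zeta$ is unitary for $|\zeta|=1$. Hence the adjoint of $\Phi$ is also such an intertwiner. Comparing the highest matrix elements gives (2), and hence (3).

By the formula for the vacuum two-point function \cite{DFJMN,JM} and the intertwining property, each matrix element of $\Phi_\al(u_1)\Phi_\beta(u_2)$ between finite vectors is a Laurent polynomial in $\zeta_1,\zeta_2$ times
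\[
(q^6z;q^4)_\infty/(q^4z;q^4)_\infty,\qquad z=\zeta_2^2/\zeta_1^2 .
\]
This series converges for $|z|<q^{-4}$. Taking $u_1=\bar u+i\pi$ and $u_2=u$ gives (5).

The span of the vectors obtained from $|\Lambda_0\rangle$ by the modes is graded by $D$ and $\phi$. By (2), its orthogonal complement is invariant under the modes. The component $\Phi_-$ is a normal ordered exponential of all the oscillators, times $e^{\al_1/2}$ and a power of $\zeta$ \cite{JM}. Hence the span contains $1\otimes e^{n\al_1/2}$ for $n\ge0$. Suppose that $Q\otimes e^{n\al_1/2}$ lies in the complement, and apply $\Phi_-(u_1)\cdots\Phi_-(u_k)$. Up to a non-zero factor, the coefficient of $1\otimes e^{(n+k)\al_1/2}$ is the polynomial $Q$ evaluated at $a_{-m}=c_m\sum_i\zeta_i^{-2m}$, with $c_m\neq0$. It vanishes for all large $k$, so $Q=0$. This proves (6).
\end{proof}

Note that $|c|^2=1/(1+s(u)^2)$, and that $1+s(u)^2$ is comparable to $1+u^2$ for $|u|\le L/2$. Up to a scalar we have, uniformly in $\vep$,
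\begin{equation}\label{h}
\Rc(u)=1+iu\gamma h+O(u^2),\qquad
h=-\tfrac12\bigl(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y-\cosh\vep\ \sigma^z\otimes\sigma^z\bigr).
\end{equation}

\subsection{The Transfer Matrix and Local Operators}

\begin{dfn}
Let $\cF$ be the space of Hilbert--Schmidt operators on $\cH$ that preserve $\cH_0$ and $\cH_1$. For $F\in\cF$ we define
\[
T(u)F=\sum_\al\Phi_\al(u)F\Phi_{-\al}(u),\qquad B(u)F=e^{-iuD}Fe^{iuD}.
\]
The vacuum is $\Omega=Z^{-1/2}e^{-\pi D}$, where $Z=\tr e^{-2\pi D}$. We write $T=T(0)$ and $\ev{A}=\ev{\Omega,A\Omega}$.
\end{dfn}

The operator $B(u)$ is the lattice boost of Tetel'man and Thacker \cite{Te,Th}.

\begin{prop}\label{T}
For real $u$ the $T(u)$ are commuting unitary operators that fix $\Omega$. They satisfy
\[
T(u)=B(u)TB(u)^{-1},\qquad T(u+i\pi)=T(u)^{-1},\qquad T(u+L)=T(u).
\]
\end{prop}

\begin{proof}
Unitarity and the first two identities follow from Proposition \ref{VO} (1)--(3). So does $T(u)\Omega=\Omega$, because
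\begin{equation}\label{cross}
\Phi_\al(u)e^{-\pi D}=e^{-\pi D}\Phi_{-\al}(u)^\dagger .
\end{equation}
To prove commutativity, apply (4) on both sides of $F$. The two $R$ matrices cancel, since $\Rc$ is invariant under transposition, spin reversal and interchange of the factors. By \eqref{D}, $B(L)$ acts on $\cF$ as conjugation by $e^{i\pi\phi}$. This conjugation commutes with $T$ by (1), which gives the last identity.
\end{proof}

For real $u_1,\dots,u_n$, the map
\[
w\mapsto\sum e_{\al_1}\otimes\cdots\otimes e_{\al_n}\otimes\Phi_{\al_n}(u_n)\cdots\Phi_{\al_1}(u_1)w
\]
is unitary from $\cH$ onto $(\C^2)^{\otimes n}\otimes\cH$. For a matrix $Y$ on $(\C^2)^{\otimes n}$, let $Y[u_1,\dots,u_n]$ be the pull-back of $Y\otimes1$. Operators on $\cH$ act on $\cF$ by left multiplication. Proposition \ref{VO} gives three rules:
\begin{align}
(Y\otimes1)[u_1,\dots,u_n,u]&=Y[u_1,\dots,u_n],\label{r1}\\
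(1\otimes Y)[u,u_1,\dots,u_n]&=T(u)^{-1}Y[u_1,\dots,u_n]T(u),\label{r2}\\
Y[\dots,u,v,\dots]&=\bigl(\Rc(u-v)^{-1}Y\Rc(u-v)\bigr)[\dots,v,u,\dots].\label{r3}
\end{align}
In \eqref{r3}, $\Rc$ acts on the two factors that are exchanged.

The spin operators of the infinite chain are $\sigma_n^k=T^{1-n}\sigma^k[0]T^{n-1}$, where $n\in\Z$ and $k=x,y,z$. By Proposition \ref{VO} (3), they are left multiplications for $n\ge1$ and right multiplications for $n\le0$. We also set
\begin{equation}\label{S}
S(u)=\tfrac12\sigma^z[u]=\phi-T(u)^{-1}\phi T(u).
\end{equation}
Thus $\phi_n=T^{-n}\phi T^n$ plays the role of $\frac12\sum_{k>n}\sigma_k^z$. Note that $\phi$ commutes with $B(u)$.

\section{Energy and Momentum}

We next determine the possible eigenvalues of $T(u)$ and bound the spin current by the energy. The eigenvalues and the Hamiltonian are the ones found in \cite{DFJMN,JM}. We give proofs on all of $\cF$ that assume nothing about the completeness of particle states.

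\subsection{The Joint Spectrum}

Define a meromorphic function $\mathsf t$ by
\[
\mathsf t(y+i\pi/2)=\prod_{k=\frac12,\frac32,\dots}\tanh\frac{kL-y}{2}\,\tanh\frac{kL+y}{2}.
\]
It satisfies $\mathsf t(u+L)=-\mathsf t(u)$ and $\mathsf t(u)\mathsf t(u+i\pi)=1$. For real $u$ we have
\[
\mathsf t(u)=\exp\Bigl(i\int_0^u\mathsf e\Bigr),\qquad
\mathsf e(u)=\sum_{k\in\Z+\frac12}\frac1{\cosh(u-kL)} .
\]

\begin{thm}\label{spec}
The joint spectral measure of the family $T(u)$ is carried by the functions
\[
\tau(u)=\pm\prod_{k=1}^n\mathsf t(u+\theta_k),\qquad n=0,2,4,\dots,\quad \theta_k\in(-L/2,L/2].
\]
The spectral subspace of $\tau\equiv1$ is $\C\Omega$.
\end{thm}

\begin{proof}
Realize $\cF$ as an $L^2$ space on which the $T(u)$ act by multiplication. The Fourier coefficients $T_k$ of $T(u)$ then act by functions $\tau_k$. Let $F=|w\rangle\langle w'|$ with finite $w,w'\in\cH_i$. By Proposition \ref{VO} (2) and (5), $T(u)F$ is holomorphic in the strip $-\pi/2<\im u<3\pi/2$. Hence $\sum_k\|T_kF\|\,|e^{2\pi iku/L}|$ converges there. Countably many such $F$ span a dense subspace. Therefore, almost everywhere, $\tau(u)=\sum_k\tau_ke^{2\pi iku/L}$ is holomorphic in this strip.

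By Proposition \ref{T}, $|\tau|=1$ on $\R$ and $\tau(u)\tau(u+i\pi)=1$ for $|\im u|<\pi/2$. So all zeros of $\tau$ lie on $\im u=\pi/2$, and there are finitely many in each period. Divide $\tau$ by the product of the $\mathsf t(u+\theta_k)$ with the same zeros. The quotient has no zeros. Its modulus is periodic and equals one on $\im u=0$ and $\im u=\pi$. Hence it is constant, and the constant has square one. Periodicity of $\tau$ forces $n$ to be even.

Suppose that $T(u)F=F$ for all real $u$, that is, $\Phi_\al(u)F=F\Phi_{-\al}(u)^\dagger$. By Proposition \ref{VO} (6), such an $F$ is determined by $F|\Lambda_0\rangle$. The solutions form a space stable under $B(u)$ and under $F\mapsto F^\dagger$, so we may assume that $F$ is homogeneous. If its degree is negative, then $F|\Lambda_0\rangle=0$ and $F=0$. If its degree is positive, the same applies to $F^\dagger$. In degree zero, $F|\Lambda_0\rangle\in\C|\Lambda_0\rangle$, so $F\in\C\Omega$.
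\end{proof}

\begin{dfn}
We define commuting self-adjoint operators $H(u)$ and $P(u)$ by
\[
aH(u)=\sum_k\mathsf e(u+\theta_k),\qquad T(u)=e^{iaP(u)},\quad-\pi<aP(u)\le\pi .
\]
We put $H=H(0)$, $P=P(0)$, $U(t,x)=e^{i(tH-xP)}$ and $\cN=1+H+|P|$. For $E\ge1$, let $\Pi_E$ be the spectral projection on $\{H\le E,\ |P|\le E\}$.
\end{dfn}

We have $T'(u)=iaH(u)T(u)$ on vectors with bounded $n$. The function $\mathsf e$ satisfies $\mathsf e(\theta+u)\le e^{|u|}\mathsf e(\theta)$, and $\mathsf e(\theta)\ge\frac a2\cosh\theta$ for $|\theta|\le L/2$. Moreover $\mathsf e(\theta)/a\to\cosh\theta$ locally uniformly. This gives the following lemma.

\begin{lem}\label{kin}
We have $H\ge\frac12\sum_k\cosh\theta_k$ and $B(u)\cN B(u)^{-1}\le2e^{|u|}\cN$. In particular $n\le2E$ and $|\theta_k|\le\log4E$ on the range of $\Pi_E$. For fixed $E$ and small $\vep$, the sign of $\tau$ is $+$ on this range, and
\[
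H(u)=\sum_k\cosh(\theta_k+u)+o(1),\qquad P(u)=\sum_k\sinh(\theta_k+u)+o(1),
\]
uniformly for bounded $u$.
\end{lem}

\subsection{The Hamiltonian and the Spin Current}

\begin{dfn}
The spin current is
\[
j=\frac{i\gamma}{a}\bigl[h_{01},\tfrac12\sigma_1^z\bigr]=\frac{\gamma}{2a}(\sigma_0^y\sigma_1^x-\sigma_0^x\sigma_1^y).
\]
We put $j_u=B(u)jB(u)^{-1}$ and $j(t,x)=U(t,x)jU(t,x)^{-1}$. For a Schwartz function $f$ on $\R^2$ we define
\[
j(f)=a\sum_{n\in\Z}\int f(t,an)\,j(t,an)\,dt .
\]
\end{dfn}

\begin{prop}\label{ham}
For every local spin operator $A$ we have $[H,A]=\frac\gamma a\sum_n[h_{n,n+1},A]$. Hence $e^{itH}$ implements the XXZ dynamics, and $\Omega$ is a translation invariant ground state. Furthermore,
\begin{equation}\label{twist}
[H,e^{i\la\phi_n}]=\frac\gamma a[h_{n,n+1},e^{i\la\phi_n}],\qquad S'(u)=aT(u)^{-1}j_uT(u),
\end{equation}
where the derivative exists in norm.
\end{prop}

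\begin{proof}
Let $Y$ act on $n$ sites. In $Y[u,0,\dots,0]$, append two arguments $0$ by \eqref{r1}, move $u$ to the last place by \eqref{r3}, and expand by \eqref{h}. The terms of order zero and one act trivially on the last factor, which can then be removed by \eqref{r1}. We obtain, in norm and uniformly in $\vep$,
\begin{equation}\label{exp}
Y[u,0,\dots,0]=Y[0,\dots,0]-iu\gamma\sum_{k=1}^{n}\bigl[h_{k,k+1},Y[0,\dots,0]\bigr]+O(u^2).
\end{equation}
Taking $Y=\frac12\sigma^z$ and conjugating by $B(u)$ gives the formula for $S'(u)$.

Suppose that $A$ is bounded and $T(u)^{-1}AT(u)$ is norm differentiable at $u=0$. If $\psi$ has bounded $n$, then $T(u)^{-1}A\psi$ is differentiable at $0$. By Fatou's lemma $A\psi$ lies in the domain of $H$, and the derivative of $T(u)^{-1}AT(u)$ equals $-iaT^{-1}[H,A]T$ on $\psi$. These $\psi$ form a core for $H$.

For local $A$, \eqref{r2} and \eqref{exp} now give the commutator. The statement on the dynamics follows by comparison with the finite volume dynamics \cite[Section 6.2.1]{BR}. For $A=e^{i\la\phi}$, we use $T(u)^{-1}AT(u)=Ae^{-i\la S(u)}$, formula \eqref{exp} and $[\phi,h_{12}]=0$. This proves the first identity of \eqref{twist} for $n=1$, and translation gives it for all $n$.
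\end{proof}

By \eqref{S}, the operator $S(u)+T(u)^{-1}S(v)T(u)$ is symmetric in $u$ and $v$. We differentiate this symmetry in $v$ and then in $u$. We also differentiate $S(u)\Omega=(1-T(u)^{-1})\phi\Omega$. The results, as forms on vectors with bounded $n$, are
\begin{align}
i[H(v),S(u)]&=j_v-T(u)^{-1}j_vT(u),\label{c1}\\
[H(v),j_u]&=[H(u),j_v],\label{c2}\\
j_u\Omega&=iH(u)\phi\Omega .\label{c3}
\end{align}

The next estimate comes from the twist argument of Bloch and of Lieb, Schultz and Mattis \cite{LSM}. It plays the part of the $\phi$-bounds of Glimm and Jaffe \cite{GJ}.

\begin{prop}\label{bound}
For a real summable sequence $(c_n)$ we have
\begin{equation}\label{L2}
\Bigl\|\Pi_E\sum_nc_n\,j(0,an)\,\Pi_E\Bigr\|\le\Bigl(\frac{2E}{\pi a}\sum_nc_n^2\Bigr)^{1/2}.
\end{equation}
Moreover $\|\Pi_Ej\Pi_E\|\le CE$. For each $k\ge0$, the norm $\|\cN^kj(f)\cN^{-k-3}\|$ is bounded by a Schwartz seminorm of $f$ that does not depend on $\vep$.
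\end{prop}

\begin{proof}
We may assume that $(c_n)$ has finite support. The operator $\phi_n$ commutes with every $\phi_k$, and with $h_{k,k+1}$ for $k\ne n$. Its double commutator with $h_{n,n+1}$ has norm one. Let $W=\exp(i\la\sum c_n\phi_n)$. By \eqref{twist}, Taylor's formula and $\gamma\le1/\pi$,
\[
0\le WHW^{-1}\le H-\la\sum_nc_n\,j(0,an)+\frac{\la^2}{2\pi a}\sum_nc_n^2 .
\]
Optimizing over $\la\in\R$ gives \eqref{L2}. Now choose $(c_n)$ with $\sum c_n^2\le CaE$ and with Fourier series equal to one near $[-2aE,2aE]$. The operator in \eqref{L2} is then $\Pi_Ej\Pi_E$. This proves the second bound.

Put $\Delta_0=\Pi_1$ and $\Delta_l=\Pi_{2^l}-\Pi_{2^{l-1}}$. The second bound shows that $\|\Delta_lj(f)\Delta_{l'}\|$ is at most $2^{\max(l,l')}$ times a seminorm of $f$. Suppose that $l\ge l'+2$. We split $\Delta_l$ into two projections. On each of them, one of the normal operators $A=H$ and $A=(T-1)/a$ satisfies $|A|\ge2^l/\pi$, whereas $|A|\le2^l/4$ on $\Delta_{l'}$. The corresponding block $Y$ of $j(f)$ therefore satisfies $\|Y\|\le C2^{-l}\|[A,Y]\|$. Up to a unitary factor, the commutator with $A$ replaces $f$ by a derivative or a difference quotient. By iteration these blocks decay faster than any power of $2^{-l}$. Summing over $l$ and $l'$ gives the last assertion.
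\end{proof}

\section{Inhomogeneous Correlation Functions}

In this section we control the expectations of the operators $Y[u_1,\dots,u_n]$ as $\vep\to0$.

\subsection{The Isotropic Limit}

The proof of the next theorem uses the reduced $q$KZ equation. Determining its solutions by their poles and their growth is an idea of Boos, Jimbo, Miwa, Smirnov and Takeyama \cite{BJMST}.

\begin{thm}\label{iso}
For fixed $Y$ and real $u_1,\dots,u_n$, the expectation $\ev{Y[u_1,\dots,u_n]}$ converges as $\vep\to0$.
\end{thm}

\begin{proof}
Write the expectation as $\tr G(u_1,\dots,u_n)Y$. For $n=1$ the matrix $G$ is diagonal and $\ev{S(u)}=0$, so $G=\frac12$. Let $n\ge2$, put $\mathbf u=(u_2,\dots,u_n)$, and let $Y$ now act on $n-1$ sites. For a matrix unit $e_{\al\beta}$, consider
\[
K(u)=Z^{-1}\tr\bigl(e^{-(2\pi+iu)D}\,e_{\al\beta}[0]\,e^{iuD}\,Y[\mathbf u]\bigr).
\]
This function is holomorphic in $0<\im u<2\pi$ and continuous on the closed strip. By H\"older's inequality it is bounded by $\|Y\|$. For real $u$, using \eqref{cross} in the second line, we find
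\begin{gather}
K(u)=\ev{e_{\al\beta}[u]\,Y[\mathbf u]},\qquad K(u+2\pi i)=\ev{Y[\mathbf u]\,e_{\al\beta}[u]},\label{KMS}\\
K(u+i\pi)=\tr G(u,\mathbf u)(e_{-\beta,-\al}\otimes Y).\nonumber
\end{gather}
Thus $G(u,\mathbf u)$ extends to $|\im u|\le\pi$. By \eqref{exp} it is Lipschitz on the boundary lines, and hence on the strip, uniformly in $\vep$. By \eqref{r3}, $G$ is equicontinuous in all its real arguments. We may therefore assume that $u_2,\dots,u_n$ are distinct.

By \eqref{r1} and \eqref{r3}, we have $Y[\mathbf u]=(M(Y\otimes1)M^{-1})[u,\mathbf u]$, where
\[
M=\Rc_{12}(u-u_2)\cdots\Rc_{n-1,n}(u-u_n).
\]
So \eqref{KMS} takes the form $G(u\pm i\pi,\mathbf u)=\mathcal A_\pm(u)G(u,\mathbf u)$ with linear maps $\mathcal A_\pm(u)$. As $\vep\to0$, these maps tend to rational functions of $u$ with at most simple poles, located at $u_k\pm i\pi$. The limiting $\Rc(\infty)$ is the permutation times $\sigma^z\otimes\sigma^z$. Hence the limiting $\mathcal A_\pm(\infty)$ permute the matrix entries up to signs.

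Let $\delta(u)$ be the difference of two subsequential limits of $G(u,\mathbf u)$. At $u=u_k$, the products in \eqref{KMS} have the form $Y'[\mathbf u]$, with a matrix $Y'$ that converges as $\vep\to0$. By induction on $n$ we get $\delta(u_k\pm i\pi)=0$. These zeros cancel the poles of $\mathcal A_\pm$. Hence the equations $\delta(u\pm i\pi)=\mathcal A_\pm(u)\delta(u)$ continue $\delta$ to an entire function, bounded on each horizontal strip.

For $|\im u|\ge2\pi$ we have $\|\mathcal A_\pm(u)\|\le1+C/|\im u|$. It follows that $\|\delta(u)\|\le C(1+|\im u|)^C$. So $\delta$ is a polynomial. It is bounded on $\R$ and has a zero, and therefore $\delta=0$.
\end{proof}

Put $\tilde S(y)=S(L/2-y)$ and $\tilde T(y)=T(L/2-y)$. A \emph{word} is a finite product of operators $\tilde S(y)$ and $\tilde T(y)^{\pm1}$ whose real arguments do not depend on $\vep$.

\begin{cor}\label{words}
The vacuum expectation of every word converges as $\vep\to0$.
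\end{cor}

\begin{proof}
Conjugation by $B(L/2)$ removes the shift $L/2$. Since the $T(v)$ commute and fix $\Omega$, we can rewrite the word inside the expectation as a product of operators
\[
T(v_1)^{-1}\cdots T(v_k)^{-1}S(u)T(v_k)\cdots T(v_1).
\]
Choose one list of arguments that contains all the lists $(v_1,\dots,v_k,u)$ which occur. By \eqref{r1}--\eqref{r3}, each factor has the form $Y[\,\cdot\,]$ for this list, with a convergent matrix $Y$. Theorem \ref{iso} applies.
\end{proof}

\subsection{Localization of Rapidities}

Let $\nu$ be the spectral measure of $\phi\Omega$ on the set of functions $\tau$. It is invariant under $\tau\mapsto\tau(\cdot+u)$. Put
\[
\chi(y)=1-\tau(L/2-y+i\pi/2),\qquad y\in\R/L\Z .
\]
Then $0\le\chi\le2$ and $\chi(\theta_k)=1$. Since $|\tau|\le1$ in $0\le\im u\le\pi$, Cauchy's estimate gives $|\chi'|\le2/\pi$.

\begin{prop}\label{g}
The function $g(y)=\int\chi(0)\chi(y)\,d\nu$ satisfies
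\[
C^{-1}\le(1+y^2)\,g(y)\le C\qquad(|y|\le L/2).
\]
\end{prop}

\begin{proof}
By the invariance of $\nu$, we have $g(u-v)=\int(1-\tau(u))(1-\tau(v))\,d\nu$ for $u,v$ in the strip $0\le\im u,\im v\le\pi$. This extends $g$ to $|\im y|\le\pi$. For real $y$, \eqref{S} and \eqref{r2} give
\[
g(y)=-\tfrac14\ev{(\sigma^z\otimes\sigma^z)[y,0]},\qquad
g(y+i\pi)+g(y-i\pi)=\ev{S(y)S(0)+S(0)S(y)}.
\]
Thus $\frac12+2g(y)$ is the probability that the two spins with arguments $[y,0]$ are opposite. Since $g\ge0$, it lies in $[\frac12,1]$.

With these arguments, $S(y)$ and $S(0)$ correspond to the matrices $\frac12\sigma_1^z$ and $\frac12\Rc(y)\sigma_1^z\Rc(y)^{-1}$. Their anticommutator equals $\frac12$ on equal spins and $\frac12(|c|^2-|b|^2)$ on opposite spins. It follows that
\[
g(y+i\pi)+2g(y)+g(y-i\pi)=\frac{\frac12+2g(y)}{1+s(y)^2}.
\]
On the Fourier mode $e^{iky}$, the left side acts by $4\cosh^2(\pi k/2)$. Hence $g$ is the convolution on $\R$ of the right side with the positive kernel $y/(2\pi^2\sinh y)$. This gives both bounds.
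\end{proof}

\begin{dfn}
Let $2\le R<L/2$. We call $\tau$ \emph{$R$-localized} if $\chi(y)\le\frac12$ for $R\le|y|\le L/2$. We denote by $\mathcal B_R$ the set of all other $\tau$.
\end{dfn}

\begin{lem}\label{loc}
\begin{enumerate}
\item[(1)] If $\tau$ is $R$-localized, then its sign is $+$, all $|\theta_k|<R$, and $n\le e^{2R}$.
\item[(2)] $\int_{\mathcal B_R}\chi(0)\,d\nu\le C/R$.
\item[(3)] For a word $W$, the spectral measure of $W\Omega$ gives $\mathcal B_R$ a mass at most $C_W/R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bound on $\theta_k$ follows from $\chi(\theta_k)=1$. The sign follows from $\chi(L/2)\le\frac12$. The bound on $n$ follows from $\frac12\le1-\chi(R)\le(\tanh R)^n$.

(2) For $\tau\in\mathcal B_R$, we have $\chi>\frac14$ on an interval of length $\frac12$ inside $\{|y|\ge R-1\}$. Hence the indicator of $\mathcal B_R$ is at most $8\int_{|y|\ge R-1}\chi\,dy$. Now apply Proposition \ref{g}.

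(3) The same indicator is at most $32\int_{|y|\ge R-1}\chi^2dy$. By \eqref{r1}--\eqref{r3},
\[
\|[T(v),S(u)]\|=|c|=(1+s(u-v)^2)^{-1/2}.
\]
Hence $\|(1-\tilde T(y)^{\pm1})W\Omega\|\le C_W/(1+|y|)$ for $|y|\le L/2$. These vectors are the boundary values of the bounded holomorphic function $(1-T(u))W\Omega$ on $0<\im u<\pi$. The Poisson kernel of the strip decays exponentially, so $\|\chi(y)W\Omega\|\le C_W/(1+|y|)$ with a new constant. Integrating the square proves (3).
\end{proof}

\section{The Continuum Limit}

We write $X=(t,x)$ and $p\cdot X=p^0t-p^1x$. A momentum in the open forward cone is parametrized as $p=m(\cosh\Theta,\sinh\Theta)$.

\begin{thm}\label{main}
For all Schwartz functions $f_1,\dots,f_n$ on $\R^2$, the limit
\[
\ev{J^1(f_1)\cdots J^1(f_n)}=\lim_{\vep\to0}\ev{j(f_1)\cdots j(f_n)}
\]
exists, and has the following properties.
\begin{enumerate}
\item[(1)] $J^1$ is a component of a conserved Hermitian vector field $(J^0,J^1)$ that satisfies the Wightman axioms \cite{SW}. These include covariance under the proper orthochronous Poincar\'e group, locality and uniqueness of the vacuum.
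\item[(2)] The energy-momentum spectrum lies in $\{0\}\cup\{p^0>0,\ p\cdot p\ge4\}$.
\item[(3)] There is a positive measure $\rho$ on $[2,\infty)$ such that
\[
\ev{J^1(X)J^1(0)}=\int\rho(dm)\int\frac{d\Theta}{4\pi}\,(p^0)^2e^{-ip\cdot X}.
\]
It satisfies
\[
\int d\rho=\frac1{2\pi},\qquad\rho([m,\infty))\le\frac C{\log m},\qquad\int m^\eta\,d\rho=\infty\quad\text{for all }\eta>0 .
\]
\item[(4)] The truncated four-point function of $J^1$ is not zero.
\end{enumerate}
\end{thm}

Subsections 4.1--4.4 contain the proof.

\subsection{Covariance and Locality}

Fix a sequence $\vep\to0$ and a free ultrafilter on it. All limits are taken along this ultrafilter. Inside the ultraproduct of the spaces $\cF$, let $\cK_E$ be the ultraproduct of the $\Pi_E\cF$. Put $\cK^0=\bigcup_E\cK_E$, and let $\cK$ be its closure.

The operators $H$ and $P$ are bounded on each $\cK_E$, so they define commuting self-adjoint operators on $\cK$. By Lemma \ref{kin} their joint spectrum is as in (2). By Theorem \ref{spec} and Lemma \ref{kin}, the kernel of $H$ is $\C\Omega$.

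By Proposition \ref{bound}, $j$ defines a Hermitian form $J^1$ on $\cK^0$ that is bounded on each $\cK_E$. By the same proposition, $j(f)$ defines an operator $J^1(f)$ preserving $\cD=\bigcap_k\operatorname{Dom}H^k$. It depends continuously on $f$ in all the graph norms. Riemann sums converge in norm on $\cK_E$, so as a form
\[
J^1(f)=\int f(X)\,U(X)J^1U(X)^{-1}\,dX .
\]
The vacuum expectations of products of the $J^1(f)$ are the limits of the lattice expectations.

By Lemma \ref{kin}, $B(u)$ defines a unitary operator on $\cK$ that preserves $\cK^0$ and $\cD$, and
\begin{equation}\label{boost}
B(u)HB(u)^{-1}=H\cosh u+P\sinh u,\qquad B(u)PB(u)^{-1}=P\cosh u+H\sinh u .
\end{equation}
We keep the notation $j_u$ for the form $B(u)J^1B(u)^{-1}$. For later use, the lattice parameter $u$ may be any bounded sequence $u_\vep$. The right sides of \eqref{boost} and \eqref{vector} then contain its limit.

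Let $f_R(X)=R^{-2}f(X/R)$. By \eqref{L2}, the norm of $J^1(f)$ on $\cK_E$ is at most $CE^{1/2}\int\|f(t,\cdot)\|_{L^2}\,dt$. For $f_R$ this is $O(R^{-1/2})$. Conjugating by $B(u)$, we obtain
\begin{equation}\label{avg}
j_u(f_R)\to0\quad\text{in norm on each }\cK_E\qquad(R\to\infty).
\end{equation}

\begin{prop}\label{cov}
There is a Hermitian form $J^0$ on $\cK^0$ such that
\begin{equation}\label{vector}
j_u=J^1\cosh u+J^0\sinh u,\qquad[H,J^0]=[P,J^1].
\end{equation}
\end{prop}

\begin{proof}
Suppose that $\sum_kc_k(\cosh u_k,\sinh u_k)=0$, and put $Y=\sum_kc_kj_{u_k}$. By \eqref{c2} and \eqref{boost},
\[
[H(v),Y]=\Bigl[\sum_kc_kH(u_k),\,j_v\Bigr]=0\qquad\text{for all }v .
\]
Thus $Y$ is translation invariant, and $Y=Y(f_R)$ whenever $\int f=1$. By \eqref{avg}, $Y=0$. This proves the first relation. The second is \eqref{c2} at $v=0$.
\end{proof}

Hence $(J^0,J^1)$ is a conserved covariant vector field on $\cD$. We take as the Hilbert space of the theory the closed subspace that it generates from $\Omega$. There $B(u)$ is strongly continuous, by covariance and continuity in the test functions. Only locality remains to be checked for (1).

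\begin{prop}
We have $[J^\mu(X),J^\kappa(X')]=0$ when $X-X'$ is spacelike.
\end{prop}

\begin{proof}
The norm of $\gamma h$ is bounded uniformly in $\vep$. The Lieb--Robinson bound \cite{LR,BR} therefore gives a constant $v_0>1$ such that
\[
\|[j(t,an),j]\|\le Ca^{-2}e^{-|n|+v_0|t|/a}.
\]
Hence $[J^1(X),J^1(X')]=0$ when $X-X'$ lies in the cone $|x|>v_0|t|$. By covariance, $[j_u(X),j_u(X')]=0$ when $X-X'$ lies in the boosted cone.

Let $C^{\mu\kappa}(X,X')$ be a matrix element of $[J^\mu(X),J^\kappa(X')]$ between vectors of $\cD$. Every spacelike vector has a neighbourhood that lies in the boosted cones for an interval of values of $u$. By \eqref{vector}, we get
\[
C^{00}=C^{11}=C^{01}+C^{10}=0
\]
at spacelike separation. Conservation in $X$ and in $X'$ then shows that $C^{01}$ is constant on each of the two components of this region. Smear $X'$ with $f_R$, where $\int f=1$ and $f$ has compact support in one open wedge. By \eqref{avg} and the bound $\|\Pi_Ej\Pi_E\|\le CE$, the result tends to zero as $R\to\infty$. So both constants vanish.
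\end{proof}

\subsection{Convergence}

We show that the correlation functions do not depend on the sequence or on the ultrafilter. This proves that the limit $\vep\to0$ exists.

Let $\cG$ be the closed span of the vectors $W\Omega$ in the ultraproduct, where $W$ runs over the words. By Corollary \ref{words}, the system $(\cG,\Omega,\tilde S,\tilde T)$ is independent of our choices, up to unitary equivalence. By Lemma \ref{loc} (1) and (3), we have $\cG\subset\cK$.

For bounded $z$ we have $\mathsf t(L/2+z)=\exp(2i\arctan e^z)+o(1)$. Since $n$ is even, it follows that on each $\cK_E$
\begin{equation}\label{light}
\tilde T(\pm y)=\exp\bigl(\pm2ie^{-y}(H\pm P)\bigr)+O(e^{-3y})\qquad(y\to+\infty).
\end{equation}
Therefore the lightlike translations are strong limits of powers of $\tilde T(\pm y)$. So $\cG$ reduces $H$ and $P$, and their restrictions to $\cG$ are independent of our choices.

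Inserting \eqref{light} in \eqref{c1} gives, as forms on $\cK^0$,
\[
[H\pm P,\,j_v]=\pm\lim_{y\to+\infty}\tfrac12e^{y}\,[H(v),\tilde S(\pm y)].
\]
Hence the first derivatives of $j_v(X)$ commute with the projection on $\cG$, and on $\cG$ they are independent of our choices. By integration, the same holds for $j_v-j_v(f_R)$ when $\int f=1$. By \eqref{avg} it holds for $j_v$ itself. Thus the smeared fields preserve $\cG\cap\cD$, and their vacuum expectations are uniquely determined.

\subsection{The Two-Point Function}

By \eqref{c3} and Proposition \ref{bound}, the images of $\nu$ under $(H,P)$ are uniformly bounded on compact subsets of the open forward cone. Their limit $\nu_\infty$ is boost invariant, so
\[
\nu_\infty=\rho(dm)\,d\Theta/4\pi .
\]
Together with \eqref{c3}, this gives the representation in (3). By \eqref{D}, the variable $\phi$ has weights proportional to $e^{-4\vep\phi^2}$ on $\frac14+\frac12\Z$. Hence $\ev\phi=0$, and the total mass of $\nu$ is
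\[
\ev{\phi^2}=(1+o(1))\,\frac L{8\pi^2}.
\]

If $\nu'$ is any shift invariant spectral measure and $A\ge0$, then
\begin{equation}\label{orbit}
\int A\,d\nu'=\frac1L\int\bar A\,d\nu',\qquad\bar A(\tau)=\int_0^LA(\tau(\cdot+u))\,du .
\end{equation}
Let $\mathcal O_R$ be the union of the shift orbits that contain no $R$-localized point. For $\tau\not\equiv1$ we have $\int_0^L\chi\,dy\ge\frac18$. Hence \eqref{orbit} and Lemma \ref{loc} (2) give $\nu(\mathcal O_R)\le CL/R$.

Now take $A=A_1(m)A_2(\Theta)$, where $A_1$ and $A_2$ are continuous, non-negative and compactly supported. We require that $\int A_2=1$, that $A_1\le1$, that $A_1=1$ on $[1,e^{3R}]$, and that $A_1=0$ beyond $2e^{3R}$. By Lemma \ref{kin}, $\bar A\le1+o(1)$ everywhere. By Lemma \ref{loc} (1), $\bar A=1+o(1)$ outside $\mathcal O_R\cup\{\tau\equiv1\}$. The point $\tau\equiv1$ has mass $\ev\phi^2=0$. Therefore
\[
\frac1{8\pi^2}-\frac CR\le\frac1{4\pi}\int A_1\,d\rho\le\frac1{8\pi^2}.
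\]
This proves the sum rule and the upper bound on the tail.

For fixed $R$ and $y$, an $R$-localized $\tau\not\equiv1$ satisfies
\[
1-\chi(y)=\prod_k\tanh\frac{y-\theta_k}2+o(1),\qquad\sum_ke^{\pm\theta_k}=me^{\pm\Theta}+o(1).
\]
It follows that $\chi(y)\le2\min(1,me^{-|y-\Theta|})+o(1)$. The set $\mathcal B_R$ contributes at most $C/R$ to $g(y)$. We let $\vep\to0$ and then $R\to\infty$ in Proposition \ref{g}. For $0<\eta\le2$ this gives
\[
\frac1{C(1+y^2)}\le4\int m^\eta e^{-\eta(|\Theta|+|y-\Theta|)/2}\,d\nu_\infty
\le C_\eta(1+|y|)e^{-\eta|y|/2}\int m^\eta\,d\rho .
\]
Since $y$ is arbitrary, the last integral is infinite. This completes the proof of (3).

\subsection{The Four-Point Function}

A generalized free field with a continuum of masses has a stress tensor with infinite fluctuations \cite{DR}. We use a version of this principle for infinitely many mass scales, with $D$ in place of the stress tensor. For $\psi\in\cK$, let $\psi^\perp$ be its component orthogonal to $\Omega$. We regard $\Theta$ as a function of $(H,P)$.

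\begin{prop}\label{unc}
Let $A_k=J^1(f_k)$ and $A'_k=J^1(f'_k)$ be finitely many smeared fields. Assume that $f_k$ and $f'_k$ are real and smooth, with compact supports in $\{x>v_0|t|\}$ and $\{x<-v_0|t|\}$ respectively. Then, with an absolute constant $C$,
\[
\Bigl|\frac d{du}\Big|_{u=0}\sum_k\ev{A'_kB(u)A_k}\Bigr|\le C\,\Bigl\|\cosh\Theta\,\Bigl(\sum_kA_kA'_k\Omega\Bigr)^{\!\perp}\Bigr\| .
\]
\end{prop}

\begin{proof}
The lattice vector $\xi=(D-\ev D)\Omega$ is fixed by $B(u)$ and is orthogonal to $\Omega$. By \eqref{D},
\[
\|\xi\|^2=\frac{\vep^2}{\pi^2}\Bigl(\operatorname{Var}(2\phi^2)+\sum_{k\ge1}\frac{k^2}{\sinh^22\vep k}\Bigr)\le CL .
\]
We apply \eqref{orbit} and Lemma \ref{kin} to the spectral measure of $\xi$. We obtain
\[
\|\Pi_E\xi\|^2\le C\log4E,\qquad\lim\|(\cosh\Theta)^{-1}\Pi_E\xi\|^2\le C\int\frac{d\Theta}{\cosh^2\Theta}.
\]
The first bound holds for all $E$ and $\vep$. The point $\tau\equiv-1$ does not affect it, since that point occurs only for $E\ge\pi/a$, where $L\le C\log E$. The second bound holds for each fixed $E$.

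Let $\psi=(\psi_\vep)$ be a family with $\|\cN\psi_\vep\|$ bounded. The first bound, summed over dyadic shells, shows that $\ev{(1-\Pi_E)\xi,\psi_\vep}\to0$ as $E\to\infty$, uniformly in $\vep$. The second bound and the Cauchy--Schwarz inequality then give
\begin{equation}\label{xi}
|\lim\ev{\xi,\psi_\vep}|\le C\,\|\cosh\Theta\ \psi^\perp\| .
\end{equation}

By the Lieb--Robinson bound, $j(f_k)$ and $j(f'_k)$ are approximated by self-adjoint local operators $Y_k$ and $Y'_k$ on the sites $n\ge1$ and $n\le0$ respectively. The errors are exponentially small in $1/a$, and are negligible below. Here $Y_k$ is a left multiplication and $Y'_k$ is a right multiplication. Hence
\[
Y(u):=\sum_kB(u)Y_kB(u)^{-1}Y'_k=e^{-iuD}Y(0)e^{iuD},
\]
where $D$ acts by left multiplication. The real function $\ev{Y(u)}$ therefore has a derivative of modulus at most $2|\ev{\xi,Y(u)\Omega}|$.

Apply the mean value theorem on $[0,u_0]$, and let $u_*$ be the limit of the intermediate points. By Lemma \ref{kin} and Proposition \ref{bound} we may use \eqref{xi}. By \eqref{boost} and \eqref{vector}, which allow a varying parameter, we obtain
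\[
\frac1{u_0}\Bigl|\sum_k\ev{A'_k(B(u_0)-1)A_k}\Bigr|\le C\,\Bigl\|\cosh\Theta\,\Bigl(\sum_kB(u_*)A_kB(u_*)^{-1}A'_k\Omega\Bigr)^{\!\perp}\Bigr\| .
\]
Since $\cosh\Theta\le H/2$, the right side is continuous in $u_*$. Letting $u_0\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (4)]
Choose a real smooth $f_0\ne0$ with compact support in $\{x>v_0|t|\}$. Put
\[
f=\partial_t^2(\partial_t^2-\partial_x^2)f_0,\qquad\hat f(p)=\int f(X)e^{ip\cdot X}dX .
\]
Define $r$ by $\hat r=(p^1\partial_{p^0}+p^0\partial_{p^1})\hat f$, so that $\hat r=\partial_\Theta\hat f$ in the forward cone. Up to a sign, $r=(x\partial_t+t\partial_x)f$, which is not zero. Both $f$ and $r$ are time derivatives of real test functions supported in $\operatorname{supp}f_0$.

By \eqref{c3}, we can identify $J^1(F)\Omega$ with the function $ip^0\hat F\in L^2(\nu_\infty)$. Then $B(u)$ acts by a shift of $\Theta$. For each $\la>0$ there are therefore fields $A_\la$ and $A'_\la$, as in Proposition \ref{unc}, such that
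\[
A_\la\Omega=\hat f(p/\la),\qquad A'_\la\Omega=\overline{\hat r(p/\la)} .
\]
Their contribution to the derivative in Proposition \ref{unc} is
\[
I(\la)=\int\omega(m/\la)\,d\rho,\qquad\omega(m)=\int\hat r(p)^2\,\frac{d\Theta}{4\pi}.
\]
Since $r$ is supported in the right wedge, we may shift $\Theta$ by $-i\pi/2$. This gives
\[
\omega(m)=\int\Bigl(\int r(X)\,e^{m(t\sinh\Theta-x\cosh\Theta)}dX\Bigr)^2\frac{d\Theta}{4\pi}.
\]
So $\omega$ is continuous, non-negative and not identically zero.

Put $w(\la)=\int\min(m/\la,\la/m)\,d\rho$. We claim that
\[
\limsup_{\la\to\infty}I(\la)/w(\la)>0 .
\]
Let $M(\Lambda)=\int\min(m,\Lambda)\,d\rho$, so that $M'(\Lambda)=\rho((\Lambda,\infty))$. We have
\[
\int_\Lambda^\infty w\,\frac{d\la}\la\le\frac{2M(\Lambda)}\Lambda,\qquad
\int_\Lambda^\infty I\,\frac{d\la}\la\ge\frac{M'(C\Lambda)}C .
\]
If $I=o(w)$, then $M'(\Lambda)=o(M(\Lambda)/\Lambda)$ as $\Lambda\to\infty$. This implies $M(\Lambda)=O(\Lambda^{1/4})$, and hence $\int m^{1/2}d\rho<\infty$. That contradicts (3), so the claim holds.

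We can thus choose $\delta>0$ and scales $\la_k$ with $\la_{k+1}\ge2\la_k$ and $I(\la_k)\ge\delta\,w(\la_k)$. Apply Proposition \ref{unc} to
\[
Q_n=\sum_{k=1}^nA_{\la_k}A'_{\la_k}/w(\la_k).
\]
The result is
\begin{equation}\label{lower}
\delta n\le C\,\|\cosh\Theta\,(Q_n\Omega)^\perp\| .
\end{equation}

Suppose that the truncated four-point function vanishes. The one-point function vanishes by \eqref{c3}. So the spectral measure of $(Q_n\Omega)^\perp$ is given by Wick's rule, that is, by the two-particle space over $L^2(\nu_\infty)$. The rapidity of a sum of two momenta lies between their rapidities, so $\cosh\Theta\le\cosh\Theta_1\cosh\Theta_2$ on that space. Put $\psi_k=\cosh\Theta\,A_{\la_k}\Omega$ and $\psi'_k=\cosh\Theta\,A'_{\la_k}\Omega$. Then
\[
\|\cosh\Theta\,(Q_n\Omega)^\perp\|^2\le2\sum_{k,l=1}^n\frac{|\ev{\psi_k,\psi_l}\ev{\psi'_k,\psi'_l}|}{w(\la_k)w(\la_l)} .
\]
Both $\hat f$ and $\hat r$ are $m^2$ times a Schwartz function. Hence
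\[
\int\cosh^2\Theta\,(|\hat f|^2+|\hat r|^2)\,d\Theta\le C\min(m,1/m)^2 .
\]
The product of $\min(m/\la_k,\la_k/m)$ and $\min(m/\la_l,\la_l/m)$ is at most $2^{-|k-l|}$. The Cauchy--Schwarz inequality then gives
\[
|\ev{\psi_k,\psi_l}|,\ |\ev{\psi'_k,\psi'_l}|\le C\,2^{-|k-l|/2}\bigl(w(\la_k)w(\la_l)\bigr)^{1/2}.
\]
So the right side of \eqref{lower} is $O(n^{1/2})$. This is a contradiction for large $n$.
\end{proof}

\subsection{Comparison with Earlier Results}

The scaling limit of Theorem \ref{main} goes back to Luther \cite{Lu} and to McCoy and Wu \cite{MW}. It is expected to be the massive sector of the $SU(2)$-invariant Thirring model, whose form factors were found by Smirnov \cite{Sm} and compared with vertex operators in \cite{JM}. Part (3) confirms two consequences of this expectation. The sum rule gives $\ev{J^1(0,x)J^1(0)}\sim-1/(4\pi^2x^2)$ as $x\to0$, which is the normalization of the level-one current algebra. The divergence of all positive moments of $\rho$ is the sign of a marginal coupling. For the current of a free massive Dirac field, in contrast, the tail of $\rho$ is $O(m^{-2})$.

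Note that the renormalization group constructions of the Gross--Neveu model \cite{GK,FMRS} use a mass term and a small coupling. Dynamical mass generation was proved in \cite{KMR} for a large number of components, with an ultraviolet cutoff. For integrable theories, Lechner constructed local algebras from scalar $S$ matrices \cite{Le}, and the non-diagonal case was reduced to a conjecture in \cite{AL}. Kozlowski proved the convergence of the two-point form factor series of the sinh-Gordon model \cite{Ko}. On the massless side of the transition, the six-vertex height function converges to the Gaussian free field for $-1\le\Delta\le-\frac12$ \cite{DKLM}. Theorem \ref{main} treats the massive side. It removes the cutoff in all $n$-point functions and needs no small parameter.

We have not identified the scattering matrix of the limit or matched its matrix elements with the formulae of \cite{Sm}. Our proof also uses the conservation of $\sigma^z$, so it does not cover the elliptic face models associated with $U_{q,p}(\slth)$.

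\end{document}
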